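\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\U}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\E}{\mathbb E}
\newcommand{\wT}{\widehat T}
\newcommand{\ep}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ev}{\operatorname{ev}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Accessibility is prevalent]{Accessibility: a property of ``almost
every''\\ partially hyperbolic diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every partially hyperbolic $C^r$ diffeomorphism of a
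closed connected manifold is stably accessible, for $2\le r\le\infty$. Here
``almost every'' is meant in the sense of prevalence. The center bundle may have
any dimension, and no integrability, bunching or pinching is assumed. This
proves the accessibility conjecture of Pugh and Shub, for general, volume
preserving and symplectic diffeomorphisms. Typical maps are even accessible
inside every connected open set. The exceptions have infinite codimension: in
almost every family with finitely many parameters, every partially hyperbolic
member is accessible.
\end{abstract}

\maketitle

\section{Introduction}

Should one expect the stable and unstable leaves of a diffeomorphism to link
each point of the manifold to every other? A partially hyperbolic diffeomorphism
has a contracted foliation, an expanded foliation, and a center direction
complementary to both. It is called \emph{accessible} if any two points can be
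joined by a path made of finitely many arcs, each lying in a leaf of one of the
two foliations. We will give a precise meaning to the following statements, and
prove them, for $2\le r\le\infty$.

(1) Almost every partially hyperbolic $C^r$ diffeomorphism is accessible, and so
is every diffeomorphism sufficiently $C^1$-close to it.

(2) For almost every such map, two points of a connected open set can be joined
by a path of the above kind without leaving that set.

(3) In almost every family with finitely many parameters, (1) and (2) hold for
all partially hyperbolic members, with no exceptional parameter values.

(4) The same is true among volume preserving diffeomorphisms and among
symplectic ones. There, all partially hyperbolic members of almost every family
are also ergodic.

The words ``almost every'' refer to prevalence, the notion developed by Hunt,
Sauer and Yorke \cite{HSY} for function spaces (see also Christensen \cite{Chr})
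and extended to groups by Mycielski \cite{Myc}. The dynamical examples in
\cite{HSY}, such as hyperbolicity of periodic orbits, are conditions on finitely
many jets at a time. They are proved with finite-dimensional spaces of
perturbations called probes. Accessibility involves entire infinite orbits, and
it calls for a different kind of measure.

Pugh and Shub \cite{PS2} conjectured that accessibility holds on an open and
dense subset of the partially hyperbolic $C^r$ diffeomorphisms, volume
preserving or not. This is one of the two halves of their program on stable
ergodicity; a recent account is in \cite{FU}. Since prevalent sets are dense,
statements (1) and (4) prove this conjecture.

Dolgopyat and Wilkinson \cite{DW} proved that stable accessibility is dense in
the $C^1$ topology. For $r\ge2$ the conjecture was known when the center has
dimension one \cite{Did,HHU,BHHTU}. In center dimension two, Avila and Viana
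\cite{AV} proved that accessibility is open, and density was obtained for skew
products \cite{AV} and for strongly bunched, dynamically coherent maps
\cite{LP}. The closest earlier work is that of Leguil and Zhang \cite{LZ}. They
allow any center dimension, and prove that stable accessibility is typical in
Kolmogorov's sense. Their maps must be dynamically coherent, center bunched and
strongly pinched, and must satisfy a further condition on the center. They also
suggest that, under pinching, the failure of accessibility has infinite
codimension. Statement (3) confirms this with no such hypothesis.

Without bunching there is a basic obstacle. The leaves depend only H\"older
continuously on the map, possibly with a very small exponent. A perturbation
moves a corner of a path directly, but it also moves the path indirectly,
whenever the orbit of a corner returns to its support. For small perturbations
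the indirect effect can be much the larger. So we never differentiate with
respect to parameters. We perturb at random on all small scales, and regard a
random path along the leaves as a random walk in a random environment. An exact
cancellation shows that two such walks, started close together, can be made to
come closer still. This links nearby points by paths with infinitely many arcs.
An argument from dimension theory then shows that finitely many arcs suffice.

Several ideas are borrowed. Random perturbations with very many parameters,
combined with large deviation bounds, appear in \cite{Tsu} and \cite{LZ}. Our
estimate for the walk is a form of the asymptotic strong Feller property of
Hairer and Mattingly \cite{HM}. The principle that bounded dimension forces local
compactness is due to Gleason and Palais \cite{GP}, and the use of isotopies to
control local homology goes back to Montgomery \cite{Mon} and Bredon \cite{Bre}.

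Section \ref{se2} gives the definitions and the standard facts that we need. The
results are stated in \S\ref{se3}. Section \ref{se4} contains the topological
part of the proof and \S\ref{se5} the probabilistic part. In \S\ref{se6} we
indicate an extension and some remaining questions.

\section{Accessibility}\label{se2}

Throughout, $M$ is a closed connected manifold of dimension $d\ge2$, and $m$ is a
smooth volume with $m(M)=1$.

\begin{definition}
A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are a
$Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$
nonzero, and a Riemannian metric such that
\[
|Df\,v^s|<|Df\,v^c|<|Df\,v^u|,\qquad |Df\,v^s|<1<|Df\,v^u|
\]
for unit vectors $v^*\in E^*$ based at the same point. The bundles $E^s$ and
$E^u$ are tangent to invariant foliations $W^s$ and $W^u$. An \emph{$su$-path} is
a concatenation of finitely many arcs in their leaves. We call $f$
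\emph{locally accessible} if, for every connected open set $U$, any two points of
$U$ are joined by an $su$-path in $U$.
\end{definition}

Taking $U=M$ shows that a locally accessible map is accessible.

\begin{definition}
Let $U$ be open. A Borel set $F$ is \emph{essentially saturated in $U$} if, for
each of the two foliations, $F\cap U$ agrees up to an $m$-null set with a union
of components of leaves in $U$.
\end{definition}

Fix a partially hyperbolic map $f_0$. Embed $M$ isometrically in some $\R^N$,
using the metric of Definition 1, and write $|x-y|$ for Euclidean distance.
Choose a smooth bundle $\tilde E^u$ close to $E^u_{f_0}$, and let $\pi^u_y$ be the
orthogonal projection of $\R^N$ onto $\tilde E^u_y$. A \emph{$u$-disc} is a $C^1$
disc of dimension $\dim E^u$ tangent to a fixed narrow cone field around
$\tilde E^u$. Everything said about $u$ has a counterpart for $s$, with time
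reversed.

Facts \ref{fa1}--\ref{fa4} are standard consequences of the graph transform
\cite{HPS}, H\"older regularity \cite{PSW} and absolute continuity
\cite{BP,PS1}. If $f_0$ is $C^2$, they hold with uniform constants for all $g$ in
a neighborhood $\U$ of $f_0$ in $\Diff^2(M)$. We call such a $\U$ a \emph{uniform
neighborhood}. If $f_0$ is only $C^1$, then parts (i) and (ii) of Fact \ref{fa1}
and Fact \ref{fa2} hold in a $C^1$ neighborhood.

\begin{fact}\label{fa1}
There are constants $\ep>0$ and $1<\kappa<\min(\lambda,2)$ with these
properties.
\begin{enumerate}
\item[(i)] The map $g$ takes $u$-discs to $u$-discs, and expands their tangent
vectors by a factor at least $\lambda$.
\item[(ii)] In a $u$-disc, an intrinsic ball of radius $\rho\le\ep$ that does not
reach the boundary is a graph of small slope over $\tilde E^u$. Its volume is
comparable to $\rho^{\dim E^u}$, and intrinsic distance from its center is at
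most $\kappa$ times Euclidean distance.
\item[(iii)] If $D$ is a $u$-disc and $g^np$, $g^np'$ are within intrinsic
distance $\ep$ in $g^nD$, then the Jacobians of $g^n|_D$ at $p$ and $p'$ have
ratio at most $C$.
\end{enumerate}
\end{fact}

Part (iii) needs no bound on the curvature of $D$. The tangent planes of $g^jD$
approach $E^u_g$ exponentially fast, and $E^u_g$ is H\"older continuous.

\begin{definition}
For small $t\in\R^N$, the \emph{move} $T^u_t=T^u_{g,t}$ sends $y$ to the unique
point $y'$ in the $\ep$-ball of $W^u_g(y)$ about $y$ such that
\begin{equation}\label{move}
\pi^u_y(y'-y-t)=0 .
\end{equation}
If $\chi:M\to[0,1]$ is smooth, $T^u_{\chi t}$ denotes the map
$y\mapsto T^u_{\chi(y)t}(y)$.
\end{definition}

A move displaces $y$ by at most $2|t|$ along its leaf. As $t$ varies near $0$,
the points $T^u_ty$ fill a neighborhood of $y$ in the leaf. Differentiating
\eqref{move} along a leaf shows that $T^u_{\chi t}$ is $C^1$-close to the identity
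there. This gives the next fact.

\begin{fact}\label{fa2}
For $|t|\le t_0(\chi)$ the map $T^u_{\chi t}$ is a homeomorphism of $M$. It
depends continuously on $t$, and on $g$ in the $C^1$ topology.
\end{fact}

\begin{fact}\label{fa3}
There is $\theta\in(0,1)$ such that $T^u_t$ changes the volume of every Borel set
by a factor between $e^{-C|t|^\theta}$ and $e^{C|t|^\theta}$.
\end{fact}

Indeed, the Jacobian of $T^u_t$ along a leaf is $1+O(|t|)$, and the conditional
measures of $m$ on plaques have densities whose logarithms are uniformly H\"older
along the plaques. This does not require $g$ to preserve $m$.

We also need moves that look at only $\tau$ iterates of $g$. Let $D^u(p)$ be the
image under $\exp_p$ of the ball of radius $2\ep$ in $\tilde E^u_p$. Define the
\emph{approximate move} $\wT^u_t=\wT^u_{g,t}$ by \eqref{move}, with the $u$-disc
$g^\tau D^u(g^{-\tau}y)$ in place of $W^u_g(y)$.

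\begin{fact}\label{fa4}
There is $c_0>0$ such that $|\wT^u_ty-T^u_ty|\le Ce^{-c_0\tau}$. Moreover, after
decreasing $\theta$,
\[
|T^u_{g,t}y-T^u_{g',t}y'|\le C\bigl(|y-y'|+d_{C^1}(g,g')\bigr)^\theta
\qquad(g,g'\in\U).
\]
\end{fact}

The point of approximate moves is that they are determined \emph{exactly} by
finitely many values of the map.

\begin{fact}\label{fa5}
Let $t$ be small and $y'=\wT^u_{g,t}y$. If $g'\in\U$ agrees with $g$ at the points
$g^{-n}y$ and $g^{-n}y'$ for $1\le n\le\tau$, then $\wT^u_{g',t}y=y'$. The same
holds for $\wT^s$ with the points $g^ny$ and $g^ny'$, $0\le n<\tau$.
\end{fact}

\begin{proof}
Put $y_n=g^{-n}y$ and $y'_n=g^{-n}y'$. These are orbit segments of $g'$ too, and
$|y_n-y_n'|\le2|t|$. We claim that $y_n'$ lies on $(g')^{\tau-n}D^u(y_\tau)$, within
intrinsic distance $4|t|$ of $y_n$. This holds for $n=\tau$. If it holds for $n$,
then after applying $g'$ the intrinsic distance is below $\ep$, and so by Fact
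\ref{fa1}(ii) it is at most $\kappa|y_{n-1}-y'_{n-1}|\le4|t|$. Thus the claim holds
for $n=0$, and $y'$ satisfies \eqref{move}. The stable case is symmetric.
\end{proof}

\section{Prevalence of accessibility}\label{se3}

A \emph{$C^r$ family} with $q\ge0$ parameters is a $C^r$ map
$(\alpha,x)\mapsto f_\alpha(x)$ from $[0,1]^q\times M$ to $M$ such that each
$f_\alpha$ is a diffeomorphism. When $q=0$ this is a single diffeomorphism. Our
main result is that one measure serves for all families.

\begin{theorem}\label{th1}
There is a probability measure $\mu$ with compact support on the group of volume
preserving $C^\infty$ diffeomorphisms of $M$ that has the following property. Let
$(f_\alpha)$ be any $C^2$ family. Then for $\mu$-almost every $h$, and for every
$\alpha$ such that $g=h\circ f_\alpha$ is partially hyperbolic,
\begin{enumerate}
\item[(a)] $g$ is locally accessible\textup;
\item[(b)] every set essentially saturated in $M$ has volume $0$ or $1$.
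\end{enumerate}
The support of $\mu$ can be placed in any $C^\infty$ neighborhood of the identity.
If $M$ is symplectic and $m$ is its normalized volume, the support can be taken
to consist of symplectic maps.
\end{theorem}

The maps $f_\alpha$ need not preserve volume. To pass from accessibility to stable
accessibility we use the following complement.

\begin{theorem}\label{th2}
Accessibility is a $C^1$-open property of partially hyperbolic diffeomorphisms.
\end{theorem}

Theorem \ref{th2} is proved in \S\ref{se4} and Theorem \ref{th1} in \S\ref{se5}.
Recall that a Borel subset $S$ of a Polish group is \emph{shy} if some probability
measure gives $aSb$ measure zero for all $a,b$ in the group. The complement of a
shy set is \emph{prevalent}.

\begin{corollary}\label{co3}
Let $2\le r\le\infty$. Let $\mathcal D$ be the group of all, of all volume
preserving, or of all symplectic $C^r$ diffeomorphisms of $M$.
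\begin{enumerate}
\item[(i)] The partially hyperbolic maps that are not accessible form a shy subset
of $\mathcal D$.
\item[(ii)] The accessible maps form a $C^1$-open and $C^r$-dense subset of the
partially hyperbolic maps in $\mathcal D$.
\item[(iii)] For each $q$, consider the $C^r$ families with $q$ parameters whose
members are partially hyperbolic and lie in $\mathcal D$. Those in which every
member is accessible form an open and dense subset.
\end{enumerate}
\end{corollary}

\begin{proof}
The set $S$ in (i) is Borel by Theorem \ref{th2}, and it is invariant under
conjugation. So $ahb\in S$ if and only if $h\circ(ba)\in S$, which has
$\mu$-probability zero by Theorem \ref{th1}. In (ii) and (iii), openness follows
from Theorem \ref{th2} and the compactness of $[0,1]^q$. Density follows from
Theorem \ref{th1} with $\mu$ supported near the identity.
\end{proof}

Part (ii) is the conjecture of Pugh and Shub. For a volume preserving $C^2$
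partially hyperbolic map, invariant sets are essentially saturated in $M$ by
Hopf's argument, and so are the sets of the Pinsker algebra (see \cite{BP,BW}).
Hence Theorem \ref{th1}(b) gives the last assertion of the introduction.

\begin{corollary}\label{co4}
Let $(f_\alpha)$ be a $C^2$ family of volume preserving maps. For $\mu$-almost
every $h$, every partially hyperbolic map of the form $h\circ f_\alpha$ is ergodic
and has the Kolmogorov property.
\end{corollary}

Burns and Wilkinson \cite{BW} proved that an accessible, center bunched, volume
preserving $C^2$ map is ergodic. Center bunching is $C^1$-open, so by Theorem
\ref{th2} the center bunched maps in Corollary \ref{co4} are stably ergodic.

\section{Isotopies and accessibility}\label{se4}

The results of this section use only the continuity of the moves.

\begin{definition}
A \emph{system of isotopies} consists of finitely many continuous families
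$(T^a_t)_{t\in D}$ of homeomorphisms of $M$, where $D$ is a closed ball about $0$
in $\R^N$ and $T^a_0$ is the identity. Let $G$ be the free group on the symbols
$[a,t]$ with $t\ne0$, and let $[a,0]$ be its unit $e$. The group $G$ acts on $M$,
with $[a,t]$ acting as $T^a_t$. A \emph{word} is a map $w:D^n\to G$ of the form
\[
w(t_1,\dots,t_n)=[a_1,t_1]^{\pm1}\cdots[a_n,t_n]^{\pm1}.
\]
A map from a compact space into $G$ is \emph{admissible} if it is the composition
of a continuous map into some $D^n$ with a word. A \emph{path} is an admissible
map $s\mapsto\gamma_s$ on $[0,1]$ with $\gamma_0=e$. It \emph{keeps $x$ in $U$} if
$\gamma_sx\in U$ for all $s$. We write $O_U(x)$ for the set of endpoints
$\gamma_1x$ of the paths that keep $x$ in $U$.
\end{definition}

There are countably many words. Products and inverses of admissible maps are
admissible, so paths can be concatenated, reversed and conjugated. In particular
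the sets $O_U(x)$ partition $U$. For the system formed by the moves $T^u_t$ and
$T^s_t$, two points are in the same orbit exactly when they are joined by an
$su$-path.

The first lemma says that paths of arbitrary complexity, as long as they stay in
a small set, reach only a compact part of the orbit.

\begin{lemma}[Compactness Lemma]\label{le5}
Suppose $G$ acts on a metrizable space $X$, with $(t,p)\mapsto w(t)p$ continuous
for every word $w$. Let $\pi:X\to M$ be a continuous equivariant map with totally
disconnected fibers. Then for each $p\in X$ there are an open set $B\ni\pi(p)$ and
a compact subset of $Gp$ that contains $\gamma_1p$ for every path that keeps
$\pi(p)$ in $B$.

In particular, each $x\in M$ has a neighborhood $B$ such that the closure of
$O_B(x)$ lies in the orbit of $x$.
\end{lemma}

\begin{proof}
By conjugation it suffices to prove this for one point of the orbit $Gp$. We use
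\v Cech cohomology with compact supports and coefficients in $\F=\mathbb Z/2$.
The compact sets $K_w=w(D^n)p$ map to $M$ with zero-dimensional fibers, so they
have dimension at most $d$ by Hurewicz's theorem \cite{HW}. Hence there is a
largest integer $k$ such that $H^k_c(V)\ne0$ for some locally closed subset $V$ of
some $K_w$. Fix such a $V$ and a nonzero linear functional $a$ on $H^k_c(V)$.

Let $Z$ be the support of $a$. This is the set of $z\in V$ such that $a$ is
nonzero on the image of $H^k_c(O)$ for every open $O\subset V$ containing $z$. It
is closed in $V$. By the Mayer--Vietoris sequence and the maximality of $k$, the
images of the $H^k_c(O)$ span $H^k_c(V)$ when $O$ runs over any open cover. So $Z$
is nonempty.

Put $S=\overline V\setminus V$. Given a path $\gamma$, form the compact sets
$W=\bigcup_s\gamma_s\overline V$ and $S'=\bigcup_s\gamma_sS$. They lie in some
$K_{w'}$. The maps $\gamma_s:(\overline V,S)\to(W,S')$ are homotopic, so the
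functional $b=a\circ\gamma_s^*$ on $H^k(W,S')=H^k_c(W\setminus S')$ does not depend
on $s$. For $O$ open in $W\setminus S'$, the restriction map
$H^k_c(O)\to H^k_c(O\cap\gamma_sV)$ is onto, because the next term of the exact
sequence is $H^{k+1}_c(O\setminus\gamma_sV)=0$. Thus the support of $b$ is
$\gamma_sZ\setminus S'$, and therefore
\[
\gamma_sZ\setminus S'=Z\setminus S'\qquad(0\le s\le1).
\]
If $z\in Z$ and we replace $\gamma$ by a short initial part, then
$\gamma_sz\notin S'$ for all $s$. We conclude that
\begin{equation}\label{inv}
\gamma_sz\in Z\quad\text{for every $z\in Z$, every path $\gamma$, and all small $s$.}
\end{equation}

Fix $z\in Z$. The fiber of $\pi|_{\overline V}$ through $z$ is compact and totally
disconnected. So $z$ has an open neighborhood $O$ in $\overline V$ such that
$\overline O\subset V$ and $\partial O$ misses this fiber. Let
$B=M\setminus\pi(\partial O)$, and let $\gamma$ keep $\pi(z)$ in $B$. Suppose that
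$\gamma_sz$ lies in the compact set $Z\cap\overline O$ for all $s\le s_0$. Then
$\gamma_{s_0}z\in Z\cap O$, and \eqref{inv} applied to $\gamma_s\gamma_{s_0}^{-1}$
shows that the same holds slightly beyond $s_0$. Hence
$\gamma_1z\in Z\cap\overline O$, as required. The last assertion is the case
$X=M$.
\end{proof}

The next lemma is the usual category argument for transitive actions (compare
\cite{AV}).

\begin{lemma}\label{le6}
If $G$ is transitive on $M$, then $O_U(x)=U$ for every connected open set $U$ and
every $x\in U$.
\end{lemma}

\begin{proof}
For each word $w$, cover $D^n$ by finitely many compact convex sets $Q$ so small
that $w(t)^{-1}w(t')x\in U$ for $t,t'\in Q$. The countably many compact sets
$w(Q)x$ cover $M$, so one of them is a neighborhood of one of its points $w(t)x$.
Then $w(t)^{-1}w(Q)x$ is a neighborhood of $x$, and it lies in $O_U(x)$. So the
sets of the partition $\{O_U(x)\}$ are open.
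\end{proof}

\begin{proposition}\label{pr7}
If a system of isotopies is transitive on $M$, then so is every system
sufficiently close to it in the uniform topology.
\end{proposition}

By Fact \ref{fa2}, this implies Theorem \ref{th2}.

\begin{proof}
Fix $x_0\in M$. We will find a chain of admissible simplices whose evaluation at
$x_0$ covers $x_0$ with nonzero degree modulo $2$.

For $U$ open, let $C_j(U)$ be the $\F$-vector space spanned by the admissible maps
$\sigma:\Delta^j\to G$ with $\sigma(\Delta^j)x_0\subset U$. These spaces form a
chain complex, and evaluation at $x_0$ is a chain map $\ev$ into the singular
chains of $U$. Subdivision is defined by precomposition, so the theorem on small
simplices holds for $C_*$. Let $\mathcal C^j$ be the sheaf associated with the
presheaf $\operatorname{Hom}(C_j(U),\F)$. Exactly as for singular cochains
\cite[\S I.7]{Bre}, every section over an open set comes from a cochain, and the
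locally zero cochains form an acyclic complex. So the $\mathcal C^j$ are flabby,
and their sections supported at $x_0$ compute the cohomology of
$C_*(M)/C_*(M\setminus x_0)$. Let $\cH^j$ be the cohomology sheaves of
$\mathcal C^*$.

\emph{We claim that each $\cH^j$ is constant near $x_0$.} Let $Y$ be the space of
germs of $\cH^j$. Left multiplication by $\gamma\in G$ is an isomorphism from
$C_*(U)$ to $C_*(\gamma U)$, so $G$ acts on $Y$ by homeomorphisms covering its
action on $M$. If $\xi$ is a section over $U$ and a path $\gamma$ keeps $z$ in $U$,
then
\begin{equation}\label{sec}
\xi(\gamma_sz)=\gamma_s\,\xi(z).
\end{equation}
To see this, represent $\xi$ near $\gamma_{s_0}z$ by a class on an open set $V$.
There is a neighborhood $V'$ of $z$ with $\gamma_sV'\subset V$ for all $s$ near
$s_0$. The resulting chain maps $C_*(V')\to C_*(V)$ are chain homotopic by the
prism construction. So $\gamma_s^{-1}\xi(\gamma_sz)$ is locally constant in $s$.

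It follows from \eqref{sec} that words act continuously on $Y$. By \eqref{sec} and
Lemma \ref{le6}, two sections over a ball that agree at one point agree
everywhere, so $Y$ is Hausdorff. For the same reason each orbit in $Y$ is open.
Being $\sigma$-compact, it is a metrizable manifold.

Suppose that for each $i$ some germ $y_i$ at $x_0$ does not extend to the ball of
radius $1/i$. Let $X$ be the set of points of $\prod_iGy_i$ whose coordinates all
lie over the same point of $M$. Apply Lemma \ref{le5} to $p=(y_i)$, and shrink $B$
to a ball about $x_0$. For each $i$, the set
\[
Y_i=\{\gamma_1y_i:\gamma\text{ keeps $x_0$ in $B$}\}
\]
is relatively compact in $Y$, so its fibers over $B$ are finite. It is open by
\eqref{sec} and Lemma \ref{le6}. Its fibers all have the same cardinality, since a
path from $x_0$ to $z$ in $B$ induces a bijection of the fibers over these points.
So $Y_i\to B$ is a finite covering, and $y_i$ extends to $B$. For large $i$ this is
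a contradiction.

Thus all germs at $x_0$ extend to sections over one ball $B$. These sections are
disjoint. By \eqref{sec} and Lemma \ref{le6} they contain every germ over $B$. The
claim is proved.

Now consider the spectral sequence
\[
E_2^{ij}=H^i_{\{x_0\}}(M;\cH^j)\ \Longrightarrow\
H^{i+j}\bigl(C_*(M)/C_*(M\setminus x_0)\bigr).
\]
By the claim, $E_2^{ij}=0$ for $i\ne d$, and $E_2^{dj}$ is the stalk of $\cH^j$ at
$x_0$. So the abutment in degree $d$ is the stalk of $\cH^0$. The same computation
for singular cochains gives $H^d(M,M\setminus x_0)=\F$. By naturality, $\ev^*$ is
the inclusion of the constants in that stalk, and so it is injective. Dually,
there is a chain $c\in C_d(M)$, with $\partial c\in C_{d-1}(M\setminus x_0)$, such
that $\ev(c)$ generates $H_d(M,M\setminus x_0)$.

The chain $c$ involves finitely many words, and $\ev(\partial c)$ misses a ball
about $x_0$. Let $B'$ be the concentric ball of half the radius. A nearby system
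defines another action of the same group $G$, and another evaluation map $\ev'$.
Short geodesics give a homotopy from $\ev(c)$ to $\ev'(c)$ during which the
boundary misses $B'$. So $\ev'(c)$ generates $H_d(M,M\setminus z)$ for every
$z\in B'$, and hence one of its simplices passes through $z$. Therefore $B'$ lies
in one orbit of the new system. Finitely many such balls cover $M$, and $M$ is
connected.
\end{proof}

\section{Random walks and accessibility}\label{se5}

Fix a uniform neighborhood $\U$. We first isolate what is needed of a random
perturbation at a single scale.

\begin{definition}\label{df5}
A \emph{$(\delta,A)$-random map} is a family $g_\omega\in\U$, depending measurably
on finitely many independent random variables $\omega=(\omega_i)_{i\in I}$, together
with points $c_i\in M$, such that the following hold.
\begin{enumerate}
\item[(i)] The value $g_\omega(y)$ depends only on the $\omega_i$ with
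$i\in I(y)=\{i:|y-c_i|\le\delta\}$.
\item[(ii)] The law of $g_\omega(y)$ has a density $\rho_y\le\delta^{-A}$ with respect
to $m$, and $\|\rho_y-\rho_{y'}\|_{L^1}\le\delta^{-A}|y-y'|$.
\end{enumerate}
\end{definition}

Put $\ell=\delta^{1/2}$. Let $t$ and $t'$ be independent and uniform in the ball of
radius $\ell$ in $\R^N$. For $g\in\U$ define
\[
P_{g,\delta}\,\phi(y)=\E\,\phi\bigl(g^{-1}T^s_{t'}\,g\,T^u_t\,y\bigr).
\]
Since $g^{-1}T^s_{t'}g$ preserves stable leaves, this describes a random walk along
$su$-paths, with steps of length $O(\ell)$. We write
$\osc(\phi,\eta)=\sup\{|\phi(x)-\phi(x')|:|x-x'|\le\eta\}$.

\begin{proposition}[One-Scale Estimate]\label{pr8}
There is $c>0$, and for each integer $A\ge1$ there is $K=K(A)\ge1$, increasing in
$A$, with the following property. Given $K'\ge K$, there are integers $J$ and $L$
such that, for every $b$ and all $\delta\le\delta_0(\U,A,K',b)$, the following
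holds for every $(\delta,A)$-random map. With probability at least $1-\delta^b$,
\begin{equation}\label{one}
\osc\bigl(P_{g,\delta}^J\phi,\ \delta^K\bigr)\le\osc\bigl(\phi,\delta^{K'}\bigr)+\delta^c
\end{equation}
for all Borel functions $\phi$ with $|\phi|\le1$ and all $g\in\U$ with
$d_{C^1}(g,g_\omega)\le\delta^L$.
\end{proposition}

The essential point is that $K$ does not depend on $K'$. We prove the proposition
at the end of the section, after showing how it is used.

\begin{proof}[Proof of Theorem \ref{th1}]
\emph{The measure.} Cover the partially hyperbolic $C^2$ diffeomorphisms by
countably many uniform neighborhoods. For each of them and each $A$, apply
Proposition \ref{pr8} with $K'=2K(A+1)$ and $b=A(L+1)$. Let $\delta_k=2^{-k}$. By a
diagonal argument, choose integers $A_k\to\infty$, with $A_k\le A_{k+1}\le A_k+1$,
that grow so slowly that for each of these neighborhoods
\[
\delta_k\le\delta_0\quad\text{and}\quad J\le k\qquad
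\text{when $A=A_k$ and $k$ is large.}
\]

Fix a background metric and a finite atlas of charts that take $m$ to Lebesgue
measure. For $v\in\R^d$ let $X_v$ be a divergence-free vector field on $\R^d$ that
is linear in $v$, has support in a fixed ball, and equals $v$ on a smaller ball of
large fixed radius. In the symplectic case use Darboux charts and Hamiltonian
fields.

At level $k$, put $\sigma_k=\delta_k^2$ and $a_k=\delta_k^{A_k/(2d)}$, and choose a
maximal $\sigma_k$-separated set $\{z_i\}$ in $M$. In a chart centered at $z_i$, let
$h_i$ be the time-one map of the field $a_kX_{\omega_i}(\,\cdot\,/\sigma_k)$. The
vectors $\omega_i$, over all points and all levels, are independent and uniform in
the closed unit ball of $\R^d$. Let $h^{(k)}$ be the composition of the $h_i$ of
level $k$, in a fixed order.

A ball of radius comparable to $\sigma_k$ meets boundedly many of the supports. So
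for each $r$ and all large $k$, the map $h^{(k)}$ is within
$C_ra_k\sigma_k^{-r}\le\delta_k$ of the identity in $C^r$. Hence
\[
h=\lim_{k\to\infty}h^{(k)}\circ\cdots\circ h^{(k_0)}
\]
exists in $C^\infty$, uniformly in the random variables. It is as close to the
identity as we wish when $k_0$ is large. Its law $\mu$ has compact support.

\emph{All small scales are good.} Fix the variables of all levels other than $k$.
For a diffeomorphism $f$ we can write $g_\omega=h\circ f=h^+h^{(k)}h^-f$, where
$h^\pm$ are fixed, preserve $m$, and are $C^1$-close to the identity. Suppose
$g_\omega\in\U$ for all values $\omega$ of the level $k$ variables. We check that
$g_\omega$ is a $(\delta_k,A_k)$-random map when $k$ is large.

Condition (i) holds with $c_i=(h^-f)^{-1}z_i$, because $C\sigma_k\le\delta_k$. For
(ii), choose $z_i$ within $\sigma_k$ of $h^-f(y)$, and fix the variables other than
$\omega_i$. Within distance $2\sigma_k$ of $z_i$, the map $h^{(k)}$ has the form
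$z\mapsto\Psi_2(\Psi_1(z)+a_k\omega_i)$ in the chart, where $\Psi_1$ and $\Psi_2$ are
fixed volume preserving maps $C^1$-close to the identity. So $\rho_y\le Ca_k^{-d}$
and $\|\rho_y-\rho_{y'}\|_{L^1}\le C|y-y'|/a_k$, which gives (ii).

Now let $(f_\alpha)$ be a $C^2$ family with $q$ parameters. At level $k$, choose a
$\delta_k^{L+1}$-dense set of $O(\delta_k^{-q(L+1)})$ parameters. Apply Proposition
\ref{pr8}, conditionally on the other levels, to each of these parameters for which
all the $g_\omega$ lie in $\U$. Once $A_k>q$, the probability that its conclusion
fails for one of them is $O(\delta_k)$. By the Borel--Cantelli lemma, almost surely
this happens for only finitely many $k$, for each of our neighborhoods $\U$.

Take such an $h$, and any $\alpha$ for which $g=h\circ f_\alpha$ is partially
hyperbolic. Then $g$ lies in one of the $\U$. For large $k$, the nearest chosen
parameter $\alpha'$ has all its maps $g_\omega$ in $\U$, and
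$d_{C^1}(g,h\circ f_{\alpha'})\le\delta_k^L$. So \eqref{one} holds for $g$ at all
large levels. Write $\cP_k=P_{g,\delta_k}^J$ and $\eta_k=\delta_k^{K(A_k)}$. Our
choice of $K'$ gives $\delta_k^{K'}\le\eta_{k+1}$. Hence for large $k$ and all
$l\ge k$, the operator $\cP_{k,l}=\cP_k\cP_{k+1}\cdots\cP_l$ satisfies
\begin{equation}\label{many}
\osc(\cP_{k,l}\phi,\eta_k)\le\osc(\phi,\eta_{l+1})+\sum_{j\ge k}\delta_j^c
\qquad(|\phi|\le1).
\end{equation}
The rest of the proof is deterministic.

\emph{A local zero-one law.} The operator $\cP_{k,l}$ is an average of compositions
with homeomorphisms. Each of these moves points along $su$-paths of length at most
$C\sum_{j\ge k}j\delta_j^{1/2}$. By Fact \ref{fa3}, each changes volume by a factor
at most $\exp(C\sum_{j\ge k}j\delta_j^{\theta/2})$.

Let $F$ be essentially saturated in an open set $U$, and let $x\in U$. Fix $k$ so
large that the volume factor is at most $2$, the sum in \eqref{many} is at most
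$1/4$, and the paths starting in the ball $B_0=B(x,\eta_k/2)$ stay in $U$. The
moves preserve null sets, so $\cP_{k,l}1_F=1_F$ almost everywhere on $B_0$. If
$\phi:M\to[0,1]$ is continuous and $l$ is large, then $\cP_{k,l}\phi$ varies by at
most $1/2$ on $B_0$, by \eqref{many}. Also
\[
\|\cP_{k,l}\phi-1_F\|_{L^1(B_0)}\le2\|\phi-1_F\|_{L^1(M)} .
\]
The right side can be made arbitrarily small, so $1_F$ is almost everywhere constant
on $B_0$. Since $M$ is connected, this proves (b).

Suppose in addition that $F$ is closed, that $x\in F$, and that $F\cap U$ is exactly
a union of components of leaves in $U$, for both foliations. Then we can take
$\phi=1$ on $F$. This gives $\cP_{k,l}\phi(x)=1$, so $\cP_{k,l}\phi\ge1/2$ on $B_0$.
The constant value of $1_F$ must then be $1$. As $F$ is closed, $B_0\subset F$.

\emph{Proof of \textup{(a)}.} Let $U$ be open and $x\in U$. Choose a smooth $\chi$
with compact support in $U$, equal to $1$ near $x$. For small $t$ the maps
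$T^u_{\chi t}$ and $T^s_{\chi t}$ form a system of isotopies, and each point of the
orbit of $x$ is joined to $x$ by an $su$-path in $U$. By Lemma \ref{le5} there is an
open neighborhood $B$ of $x$, on which $\chi=1$, such that the closure $F$ of
$O_B(x)$ lies in this orbit.

If $y\in B$ and $t$ is small, the path $s\mapsto T^u_{\chi st}$ keeps all points near
$y$ in $B$. Passing to closures, $y\in F$ if and only if $T^u_ty\in F$. The same
holds for stable moves. So $F\cap B$ is a union of components of leaves in $B$, for
both foliations. By the previous step, $F$ is a neighborhood of $x$. Thus all points
near $x$ are joined to $x$ by $su$-paths in $U$. When $U$ is connected, (a) follows.
\end{proof}

We turn to Proposition \ref{pr8}. Approximate moves will be taken with
$\tau=\lceil\log^2(1/\delta)\rceil$. A quantity is \emph{negligible} if it is
$O(\delta^b)$ for every $b$; an example is $e^{-c_0\tau}$. Constants $C$ may depend on
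$\U,A,K'$ and the order of a moment, but not on $\delta$.

\begin{lemma}\label{le9}
Let $p=\wT^u_{g,t}y$, with $t$ uniform in the ball of radius $\ell$. Let
$\Phi=g^{n-1}g'$, where $n\ge1$ and $g,g'\in\U$. For $w\in M$ and $\rho>0$, each of
the events
\[
|p-w|\le\rho,\qquad|\Phi p-w|\le\rho,\qquad|\Phi p-p|\le\rho,\qquad
|g^{-n}p-p|\le\rho
\]
has probability at most $C\rho/\ell$. In the last event we assume $n\le\tau$. The
same holds for stable moves, with time reversed.
\end{lemma}

\begin{proof}
We may assume that $\rho/\ell$ is small. The point $p$ lies within $2\ell$ of $y$ on a
$u$-disc, with density at most $C\ell^{-\dim E^u}$. This settles the first event. If
two points $p,p'$ satisfy the last inequality, then
\[
|p-p'|\le2\rho+|g^{-n}p-g^{-n}p'|\le2\rho+(\kappa/\lambda)|p-p'|,
\]
so $|p-p'|\le C\rho$. This reduces the last event to the first.

Let $D$ be the ball of radius $20\ell$ about $y$ in the $u$-disc, and let $E\subset D$
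be the set of possible $p$ satisfying the second inequality, or the third. Suppose
$p,p'\in E$, and their images are at intrinsic distance $\zeta\le2\ell$ in $\Phi D$. By
Fact \ref{fa1},
\[
\zeta/\kappa\le|\Phi p-\Phi p'|\le2\rho+\zeta/\lambda,
\]
so $\zeta\le C\rho$. Take a maximal $2\ell$-separated subset of $\Phi E$. The intrinsic
balls of radius $C\rho$ about its points cover $\Phi E$. The open balls of radius $\ell$
about them are disjoint and lie in $\Phi D$. By Fact \ref{fa1}(ii) and (iii), $E$
occupies a fraction at most $C\rho/\ell$ of $D$.
\end{proof}

Fix a $(\delta,A)$-random map and write $g=g_\omega$. We compare the walk with versions
in which, at certain steps, the middle copy of $g$ is drawn afresh. Let
$\omega^1,\dots,\omega^J$ be independent copies of $\omega$. Given a \emph{pattern}
$\sigma\in\{0,1\}^J$, put $g_j=g$ if $\sigma_j=0$ and $g_j=g_{\omega^j}$ if $\sigma_j=1$.
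Starting from $y_0=x$, define
\[
p_j=\wT^u_{g,t_j}y_{j-1},\qquad z_j=g_j(p_j),\qquad
y_j=g^{-1}\wT^s_{g,t'_j}z_j\qquad(1\le j\le J),
\]
with all $t_j,t_j'$ independent and uniform in the ball of radius $\ell$. We call the
points $p_j$ the \emph{pivots} of the walk. Its \emph{trace} is the list of the
$O(\tau)$ points
\[
y_j,\quad g^{-n}y_{j-1},\quad g^{-n}p_j,\quad g^{n-1}z_j,\quad g^ny_j
\qquad(1\le j\le J,\ 1\le n\le\tau).
\]
By Fact \ref{fa5} and induction on $j$, we have the following.
\begin{enumerate}
\item[($*$)] Keep $x$ and the $t_j,t_j'$ fixed. Change $\omega$, the $\omega^j$ and
$\sigma$ in any way that preserves the values of $g$ on the trace and the values
$g_j(p_j)$. Then the walk and its trace do not change.
\end{enumerate}
A walk is \emph{good} if each pivot is farther than $2\delta$ from the other pivots and
from the trace.

\begin{lemma}\label{le10}
There is $c_1\in(0,1/5]$, depending only on $\U$, such that for all fixed $x$, $\sigma$,
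$\omega$ and $\omega^1,\dots,\omega^J$, the walk fails to be good with probability at
most $C\tau\delta^{c_1}$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge\lambda$ be a Lipschitz constant for the maps in $\U$ and their inverses.
Put $c_1=\log\lambda/(5\log\Lambda)$. It is enough to show that each pivot $p_j$ is
within $2\delta$ of each other listed point $w$ with probability at most
$C\delta^{c_1}$. We apply Lemma \ref{le9} to a single move, conditionally on the earlier
moves.

If $w$ is determined before $t_j$ is chosen, use the move that produces $p_j$. If $w=p_i$
with $i>j$, or $w=g^{n-1}z_i$ with $i\ge j$, use the move that produces $p_i$; for $i=j$
this is the third event of Lemma \ref{le9}. If $w=g^{-n}y_i$ with $n\ge0$ and $i\ge j$,
use the stable move of step $i$. If $w=g^{-n}p_j$, use the last event of the lemma. In
all these cases the probability of $|w-p_j|\le\rho$ is at most $C\rho/\ell$, for every
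$\rho$.

There remain the points $w=g^{-n}p_i$ with $i>j$, and $w=g^ny_i$ with $i\ge j$, where
$1\le n\le\tau$. For these the iteration contracts the last move. Suppose first that
$\Lambda^n\le\delta^{-1/5}$. Then $|w-p_j|\le2\delta$ forces the endpoint of that move
into a ball of radius $2\delta^{4/5}$ that is already determined. This has probability at
most $C\delta^{3/10}$.

Otherwise $\lambda^{-n}\le\delta^{c_1}$. Then $g^{-n}p_i$ is within $C\ell\delta^{c_1}$ of
$g^{-n}y_{i-1}$, and $g^ny_i$ is within $C\ell\delta^{c_1}$ of $g^{n-1}z_i$. These two
points were treated above, and we apply that bound with $\rho=C\ell\delta^{c_1}$.
\end{proof}

Write $P=P_{g,\delta}$, and define
\[
Q\phi(y)=\E\,\phi\bigl(g^{-1}T^s_{g,t'}\,g_{\omega'}\,T^u_{g,t}\,y\bigr),\qquad R=P-Q,
\]
where the expectation includes an independent copy $\omega'$ of $\omega$. The operators
$P,Q,R$ still depend on $\omega$. We have
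\begin{equation}\label{expand}
P^J=\sum_{k=0}^{J-1}R^kQP^{J-k-1}+R^J .
\end{equation}

Let $\eta=\delta^{K'}$. Choose a partition of unity $\{\phi_i\}$ with $O(\eta^{-d})$
members, each with Lipschitz constant $O(1/\eta)$ and support of diameter at most $\eta$.
Put
\[
\psi_{k,i}=QP^{J-k-1}\phi_i,\quad\beta_k=\delta^{-A-1}\eta^d\quad(k<J),\qquad
\psi_{J,i}=\phi_i,\quad\beta_J=2 .
\]
By Definition \ref{df5}(ii) and Fact \ref{fa3}, for $k<J$ we have
$\psi_{k,i}\le C\delta^{-A}\int\phi_i\,dm$. So for small $\delta$ and all $k$ and $\omega$,
\begin{equation}\label{beta}
0\le\psi_{k,i}\le\beta_k/2 .
\end{equation}
The next lemma is the heart of the proof. It shows that each factor $R$ gains a fixed
power of $\delta$.

\begin{lemma}[Cancellation Lemma]\label{le11}
Let $x\in M$ and $1\le k\le J$. Outside a set of $\omega$ of negligible probability,
uniformly in $x$,
\[
\sum_i|R^k\psi_{k,i}(x)|\le C\eta^{-d}\beta_k\,\delta^{k/25}+C\tau\delta^{c_1}.
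\]
\end{lemma}

\begin{proof}
Consider the $2^k$ patterns in which $\sigma_1,\dots,\sigma_k$ are arbitrary,
$\sigma_{k+1}=1$ if $k<J$, and the remaining entries are $0$. Put
$|\sigma|=\sigma_1+\dots+\sigma_k$, and let
\[
Z_i(\omega)=\sum_\sigma(-1)^{|\sigma|}\,
\E\bigl[1_{\mathrm{good}}\,\phi_i(y_J)\bigm|\omega\bigr].
\]
With exact moves and without the indicator, this would equal $R^k\psi_{k,i}(x)$. By Fact
\ref{fa4}, replacing exact moves by approximate ones changes the endpoint by a negligible
amount. Since $\sum_i\phi_i=1$, Lemma \ref{le10} gives
\[
\sum_i|R^k\psi_{k,i}(x)-Z_i|\le C\tau\delta^{c_1}\qquad\text{for every }\omega.
\]
So it suffices to show that $|Z_i|\le\beta_k\delta^{k/25}$ outside an event of negligible
probability.

Fix an integer $\nu$. The moment $\E Z_i^{2\nu}$ is an integral over $2\nu$ walks, indexed
by $a$, and a sum over their patterns $\sigma^a$. The walks share the environment $\omega$,
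but each has its own moves and its own copies $\omega^{a,j}$. The integrand is
\[
\prod_a(-1)^{|\sigma^a|}\,1_{\text{walk $a$ is good}}\;\phi_i(y^a_J).
\]
Call a pivot $p^a_j$ with $j\le k$ \emph{free} if it is farther than $2\delta$ from all the
pivots and traces of the other walks.

Suppose that all the walks are good and some pivot is free. Let $p=p^a_j$ be the first free
pivot, in lexicographic order of $(a,j)$. Exchange the coordinates of $\omega$ and
$\omega^{a,j}$ that are indexed by $I(p)$, and change $\sigma^a_j$ to $1-\sigma^a_j$.

The set $I(p)$ is disjoint from $I(w)$ for every other pivot $w$ and every trace point $w$,
of any of the walks. So $g$ does not change at these points. At $p$, step $j$ of walk $a$
reads the same coordinates as before, now stored in the other copy. By ($*$), all the walks
and traces stay the same. In particular they are still good, and $p$ is still the first free
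pivot.

Our operation is therefore an involution. On each of finitely many measurable pieces it
exchanges independent, identically distributed coordinates, so it preserves the measure. It
reverses the sign of the integrand. Hence these configurations contribute exactly zero.

Now suppose that no pivot is free. For each $a$ and each $j\le k$, choose a walk
$a'(a,j)\ne a$ that has a pivot or trace point within $2\delta$ of $p^a_j$. Select each walk
independently with probability $1/2$. For a given $a$, the probability is at least $1/4$
that $a$ is selected and that $a'(a,j)$ is unselected for at least $k/2$ values of $j$. So
there is a set $S$ of at least $\nu/2$ walks with the following property. Each walk in $S$
has at least $k/2$ of its first $k$ pivots within $2\delta$ of the set $\mathcal N$ formed by
the pivots and traces of the walks outside $S$.

Fix $S$, the patterns, $\omega$, and the walks outside $S$. Then $\mathcal N$ is a fixed set
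of $O(\tau)$ points, and the walks in $S$ are independent. By Lemma \ref{le9}, given its
past, each pivot falls within $2\delta$ of $\mathcal N$ with probability at most
$C\tau\delta/\ell\le\delta^{1/3}$. Given the first $k$ steps, the expectation of
$\phi_i(y_J)$ is $\psi_{k,i}(y_k)$ up to a negligible error, and so it is at most $\beta_k$
by \eqref{beta}. Thus each walk in $S$ contributes a factor at most
$2^k\delta^{k/6}\beta_k$. Integrating over the other walks gives a factor at most $\beta_k$
for each. Summing over $S$ and the patterns,
\[
\E Z_i^{2\nu}\le C\beta_k^{2\nu}\delta^{k\nu/12}.
\]
By Markov's inequality, $|Z_i|>\beta_k\delta^{k/25}$ has probability at most
$C\delta^{k\nu/300}$. Since $\nu$ is arbitrary, this is negligible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr8}]
Choose the constants in the following order:
\[
n=25(A+2),\qquad K=(A+1)\theta^{-2n},\qquad J\ge\max\bigl(n,\,25(dK'+1)\bigr),
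\]
and then $L\ge K$ with $L\theta^{2J}\ge(d+1)K'+1$. Let $X$ be a $\delta^L$-dense set of
$O(\delta^{-dL})$ points of $M$. Outside an event of negligible probability, Lemma
\ref{le11} holds for all $x\in X$ and all $k$. For $n\le k\le J$ our choices give
$\eta^{-d}\beta_k\delta^{k/25}\le2\delta$. Hence
\begin{equation}\label{late}
\sum_{k=n}^J\sum_i|R^k\psi_{k,i}(x)|\le C\tau\delta^{c_1}\qquad(x\in X).
\end{equation}

The terms with $k<n$ are regular in $x$. If $|\psi|\le1$, then Definition \ref{df5}(ii) and
Fact \ref{fa4} give $|Q\psi(y)-Q\psi(y')|\le C\delta^{-A}|y-y'|^\theta$. The operator $R^k$
is a signed sum of $2^k$ averages of compositions with maps that are H\"older with exponent
$\theta^{2k}$. Taking $\psi=P^{J-k-1}\sum_i\pm\phi_i$ with suitable signs, we obtain
\begin{equation}\label{early}
\sum_i|R^k\psi_{k,i}(x)-R^k\psi_{k,i}(x')|\le C\delta^{-A}|x-x'|^{\theta^{2n}}\le C\delta
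\end{equation}
whenever $k<n$ and $|x-x'|\le3\delta^K$.

By \eqref{expand}, \eqref{late} and \eqref{early},
\[
\sum_i|P^J\phi_i(x)-P^J\phi_i(x')|\le C\tau\delta^{c_1}
\]
for $x,x'\in X$ with $|x-x'|\le3\delta^K$. Now move the starting point by at most $\delta^L$,
and replace $g_\omega$ by any $g\in\U$ with $d_{C^1}(g,g_\omega)\le\delta^L$. By Fact
\ref{fa4}, the endpoint of the walk moves by at most $C\delta^{L\theta^{2J}}$. This changes
the sum by at most $C\eta^{-d-1}\delta^{L\theta^{2J}}\le C\delta$. So with $c=c_1/2$ and
$\delta$ small,
\[
\sum_i|P_{g,\delta}^J\phi_i(x)-P_{g,\delta}^J\phi_i(x')|\le\delta^c
\qquad\text{for all $x,x'\in M$ with }|x-x'|\le\delta^K .
\]

Finally, let $|\phi|\le1$. Let $b_i$ be the mean of the supremum and the infimum of $\phi$ on
the support of $\phi_i$. Then $|b_i|\le1$ and
$|\phi-\sum_ib_i\phi_i|\le\frac12\osc(\phi,\eta)$. Together with the last display, this gives
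\eqref{one}.
\end{proof}

\section{Extensions of the results}\label{se6}

We have perturbed by composition, which is natural on a manifold. On the torus
$\mathbb T^d$ one can also perturb by addition, as in the original definition of prevalence
\cite{HSY}. Replace $h\circ f$ by $f+\sum a_k\omega_i\chi_i$. Here the sum runs over all
levels $k\ge k_0$ and all their points $z_i$, and $\chi_i$ is a bump function at scale
$\sigma_k$ that equals $1$ on $B(z_i,2\sigma_k)$. The two conditions of Definition \ref{df5}
are then immediate, and the proof of Theorem \ref{th1} is unchanged. So for every $C^r$ map
$f$ of $\mathbb T^d$, with $r\ge2$, the functions $v\in C^r(\mathbb T^d,\R^d)$ for which
$f+v$ is a partially hyperbolic diffeomorphism that is not accessible form a shy set in the
linear sense.

The other half of the program of Pugh and Shub asks whether accessibility implies ergodicity
without center bunching. We have not proved this. Corollary \ref{co4} gives ergodicity for
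typical maps, but the estimate \eqref{many} behind it involves all small scales, and we do
not know that it survives perturbation. For the same reason we do not know whether local
accessibility, like accessibility, holds on an open and dense set.

\end{document}
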